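\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\C}{{\mathbb C}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sW}{{\mathcal W}}
\newcommand{\gX}{{\mathfrak X}}
\newcommand{\gm}{{\mathfrak m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Img}{Im}
\DeclareMathOperator{\Rea}{Re}

\newtheoremstyle{citing}{}{}{\itshape}{}{\bfseries}{.}{.5em}{\thmnote{#3}}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
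\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{citing}
\newtheorem*{custom}{}
\numberwithin{equation}{section}

\title{Elliptic curves on holomorphic symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every projective irreducible symplectic manifold with $b_2\geq 7$ contains a surface which is covered by curves of genus one and on which the symplectic form does not vanish. On a very general polarized manifold these surfaces are Zariski dense. The results apply to all known deformation types and to all polarizations.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

By a theorem of Bogomolov and Mumford \cite{MM83}, a projective K3 surface contains a rational curve and a one-parameter family of curves of geometric genus one. The statement on rational curves has been studied extensively for irreducible symplectic manifolds of higher dimension, see \cite{Ra95,AV15,CMP24,MP18}. We extend the statement on curves of genus one.

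Let $X$ be a projective irreducible symplectic manifold with symplectic form $\sigma$. By a \emph{symplectic elliptic surface} in $X$ we mean an irreducible surface $\Sigma\subset X$ which is covered by an algebraic family of curves whose general member has geometric genus one, and such that $\sigma$ does not vanish identically on the smooth locus of $\Sigma$. Our main result is

\begin{custom}[Theorem \ref{thm existence}]
Every projective irreducible symplectic manifold with $b_2\geq 7$ contains a symplectic elliptic surface.
\end{custom}

All known irreducible symplectic manifolds have $b_2\geq 7$. The closest earlier work is that of Nesterov and Oberdieck \cite{NO21}. They show that the elliptic curves of minimal degree on the variety of lines of a general cubic fourfold are parametrized by a smooth curve of genus $631$. More generally, they express counts of elliptic curves by Gromov--Witten invariants, subject to a transversality statement. To my knowledge, existence for all polarizations was not known even for manifolds of $\mathrm{K3}^{[n]}$-type. On a very general manifold we find many such surfaces.

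\begin{custom}[Theorem \ref{thm density}]
Let $(X,h)$ be a polarized irreducible symplectic manifold with $b_2\geq 7$. On a very general deformation of $(X,h)$ the union of the non-isotrivial symplectic elliptic surfaces is Zariski dense. It is dense in the Euclidean topology for all deformations in a countable intersection of dense open subsets of $\Def(X,h)$.
\end{custom}

Since $\sigma$ survives on these surfaces, we obtain

\begin{custom}[Corollary \ref{cor transcendental}]
Let $X$ be a projective irreducible symplectic manifold with $b_2\geq 7$. There are a smooth projective surface $Y$ with a fibration in curves of genus one and a morphism $Y\to X$ such that the transcendental part of $H^2(X,\Q)$ injects into $H^2(Y,\Q)$.
\end{custom}

Rational curves are usually constructed by finding a family of the expected dimension on a special manifold. Such a family deforms wherever its class remains a Hodge class \cite{Ra95,AV15}. In genus one the expected dimension is $1$, and the curves at hand exceed it. Indeed, if $\dim X=2n$, an elliptic curve in a smooth fiber of a Lagrangian fibration already has an $(n-1)$-dimensional family of translates. One has to find out which of them, if any, survive a deformation.

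We work on a manifold with two Lagrangian fibrations. We take an \'etale cover of an elliptic curve in a fiber of the first one and attach rational curves from the singular fibers of the second one. As in Voisin's study of Lagrangian submanifolds \cite{Vo92}, contraction with $\sigma$ turns the first order obstruction into a Hodge theoretic expression. It turns out to be the differential of an explicit function on the space of translates. The number of attached curves determines the class of the comb, and their distribution over the sheets of the cover determines the function. We can therefore make the class proportional to the polarization and, at the same time, give the function a nondegenerate critical point. At such a point the comb deforms.

Two of our inputs are recent preprints. One is the proof of the SYZ conjecture \cite{EM26,OA26}. The other is Varvak's computation \cite{Va26} of the Mumford--Tate group of a general Lagrangian fibration, which rests on a result of Lehn \cite{Le16} on singular fibers. The bound on $b_2$ comes from Varvak's theorem.

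The paper is organized as follows. Section \ref{sec two} provides the special manifolds and the rational curves. In section \ref{sec fibers} we find the elliptic curves and the critical points. The deformation argument occupies section \ref{sec combs}, and the two theorems are deduced in section \ref{sec main}. Section \ref{sec applications} contains the corollary and some open questions.

\section*{Notations and conventions}

The ground field is $\C$. An \emph{irreducible symplectic manifold} is a simply connected compact K\"ahler manifold $X$ such that $H^0(\Omega^2_X)$ is spanned by a symplectic form $\sigma$. We write $\dim X=2n$ and assume $n\geq 2$ throughout. The integral Beauville--Bogomolov form is denoted by $q$, and we use it to identify $H_2(X,\Q)$ with $H^2(X,\Q)$. See \cite{Hu99} for the basic theory.

Let $\gX\to M=\Def(X)$ be the Kuranishi family, with fibers $X_\mu$. For a nonzero rational $(1,1)$-class $\ell$ we write $M_\ell\subset M$ for the smooth hypersurface on which $\ell$ stays of type $(1,1)$. Thus $M_h=\Def(X,h)$ for an ample class $h$. \emph{Very general} means outside a countable union of proper closed analytic subsets. A symplectic elliptic surface is \emph{non-isotrivial} if its covering family can be chosen with nonconstant $j$-invariant.

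\section{Manifolds with two Lagrangian fibrations}\label{sec two}

We call a Lagrangian fibration \emph{generic} if the Mumford--Tate group of its very general fiber is $\mathrm{GSp}_{2n}$. The very general fiber is then simple. A generic fibration is not isotrivial by \cite[Theorem 1.2]{Va26}, so its period map is generically finite by \cite{Ba22}. We use the following facts for manifolds with $b_2\geq 7$.

\begin{enumerate}
\item[(F1)] There is an integer $c>0$, depending only on the deformation type, with the following property. If $X$ is projective and $\NS(X)$ contains no class $\delta$ with $-c\leq q(\delta)<0$, then the ample cone is the positive cone of $\NS(X)_\R$. See \cite{AV15,AV20}.
\item[(F2)] A nonzero nef class $\ell\in\NS(X)$ with $q(\ell)=0$ has a multiple which is the pullback of an ample class under a Lagrangian fibration. See \cite[Theorem 1.2]{EM26} and \cite{OA26}.
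\item[(F3)] This fibration deforms over $M_\ell$ by \cite{Ma16}, and it is generic over a very general point of $M_\ell$ by \cite[Theorem 1.6]{Va26}.
\item[(F4)] The space $M_\ell$ is foliated by the lines $\sigma+\C\ell$ of the period domain. Along these lines the base and the fibers of the fibration do not change. See \cite{Ve15}.
\end{enumerate}

Manifolds with two fibrations have been used for other purposes in \cite{KLV14,HS26}. We need them to be dense in a given polarized family. Let $d_0$ be the absolute value of the discriminant of $H^2(X,\Z)$.

\begin{definition}
A projective irreducible symplectic manifold is \emph{doubly fibered} if it has Picard number two and carries two generic Lagrangian fibrations $\pi_1,\pi_2$ whose primitive nef classes satisfy $q(\ell_1,\ell_2)>d_0$.
\end{definition}

\begin{proposition}\label{prop special}
Let $(X,h)$ be polarized with $b_2\geq 7$. The points $\mu\in M_h$ for which $X_\mu$ is doubly fibered are dense in $M_h$.
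\end{proposition}

\begin{proof}
It is enough to find such points arbitrarily close to $0$. Consider the affine quadric $\{w\in h^\perp \mid q(w)=-q(h)\}$. By Meyer's theorem $h^\perp_\Q$ is isotropic. Hence the quadric has a rational point, and its rational points are dense among its real points. Choose a real point $w_\infty$ of the quadric which is of type $(1,1)$ and is not rational. Let $w$ be a rational point close to $w_\infty$. The hypersurface $Z\subset M_h$ on which $w$ has type $(1,1)$ passes close to $0$, and the denominator of $w$ tends to infinity as $w\to w_\infty$.

Put $d=q(h)$. Suppose that $\delta=xh+yw$ is an integral class with $-c\leq q(\delta)<0$. Then $dx=q(\delta,h)$ is an integer, and $(dy)^2-(dx)^2=-d\,q(\delta)$ is a positive integer which is at most $cd$. So $dy$ is a nonzero integer with $|dy|\leq cd$. This bounds the denominator of $w=(d\delta-dx\,h)/dy$. Thus there is no such $\delta$ if $w$ is close enough to $w_\infty$.

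The classes $h\pm w$ are isotropic. Let $\ell_1=N_1(h+w)$ and $\ell_2=N_2(h-w)$ be their primitive integral multiples with $N_i>0$. As $dN_i=q(\ell_i,h)$ is an integer, a bound on $N_i$ would again bound the denominator of $w$. So we may assume that $q(\ell_1,\ell_2)=2dN_1N_2>d_0$.

At a very general point of $Z$ the Picard number is two, and $\ell_1,\ell_2$ define Lagrangian fibrations by (F1) and (F2). Near such a point $Z$ is a hypersurface in $M_{\ell_i}$. It is transversal to the lines of (F4), because $q(h,\ell_i)\neq 0$. By (F3) and (F4), both fibrations are generic over a very general nearby point of $Z$.
\end{proof}

\begin{lemma}\label{lem uniruled}
Let $\pi:X\to B$ be a Lagrangian fibration of a projective irreducible symplectic manifold. Some prime divisor of $X$ is covered by rational curves which are contracted by $\pi$.
\end{lemma}

\begin{proof}
By \cite[Theorem 1.3]{HO09}, see also \cite{HO11}, the reduced fiber over a general point of a prime divisor of $B$ is smooth or has uniruled components. Suppose that it is always smooth. Let $\Gamma\subset B$ be a general complete intersection curve. Then $X_\Gamma=\pi^{-1}(\Gamma)$ is smooth, and the vectors tangent to the reduced fibers form a subbundle $\mathcal T\subset T_{X_\Gamma}$. After a finite base change and normalization, $X_\Gamma\to\Gamma$ becomes a smooth family of abelian varieties, and $\mathcal T$ becomes its relative tangent bundle, which is a pullback from the base curve. The class of the line bundle $T_{X_\Gamma}/\mathcal T$ is a rational multiple of the class of a fiber, and the normal bundle of $X_\Gamma$ is a pullback from $\Gamma$. Hence $c_2(X)$ restricts to zero in $H^4(X_\Gamma,\Q)$.

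On the other hand, $\int_X c_2(X)\alpha^{2n-2}=c'q(\alpha)^{n-1}$ with a constant $c'>0$, see \cite{Hu99}. If $\ell$ is the class of the fibration and $h$ is ample, this gives $\int_X c_2(X)\ell^{n-1}h^{n-1}>0$, a contradiction.
\end{proof}

\subsection{The rational curves}\label{subsec setting}
Until the end of section \ref{sec combs} we fix a doubly fibered manifold $X$ with an ample class $h$. We number the fibrations so that
\[
h=a_1\ell_1+a_2\ell_2,\qquad a_1\geq a_2>0 .
\]
Let $D$ be a prime divisor given by Lemma \ref{lem uniruled} for $\pi_2$. Choose an irreducible component $H$ of $\Hom(\P^1,X)_{\rm red}$ whose general member is birational onto its image and contracted by $\pi_2$, and whose members cover a dense subset of $D$. Since $X$ is not uniruled, all of them map into $D$. Let $R$ be their class and put $\rho=\ell_1\cdot R$. Let $H^\circ\subset H$ be the dense open set of maps which are birational onto their image and are smooth points of $\Hom(\P^1,X)_{\rm red}$.

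\begin{lemma}\label{lem teeth}
The following hold.
\begin{enumerate}
\item The class of $D$ is a positive multiple of $\ell_2$. Moreover $D\cdot R=0$ and $\rho>1$.
\item There is a rational number $0<\theta<1$ such that $[E]+\theta\,(D\cdot E)\,R$ is a positive multiple of $h$ for every curve $E$ contracted by $\pi_1$.
\item There is a dense Zariski open subset $D^\circ$ of the smooth locus of $D$ such that for $p\in D^\circ$ the maps $r\in H^\circ$ with $r(0)=p$ form a nonempty family of dimension two. For each of them, $T_pD$ is the kernel of $\sigma(\,\cdot\,,r'(0))$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\ell_2\cdot R=0$. By the Fujiki relation, $D\cdot\ell_2^n\cdot h^{n-1}=0$ gives $q(D,\ell_2)=0$. As the Picard number is two, $D$ and $R$ are multiples of $\ell_2$. Thus $D=b\ell_2$ with an integer $b\geq 1$, and $R=\rho\,\ell_2/q(\ell_1,\ell_2)$. Since $d_0R\in H^2(X,\Z)$, we get $\rho\geq q(\ell_1,\ell_2)/d_0>1$. This proves (1). In the same way $[E]=\kappa\ell_1$ with $\kappa>0$, so that
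\[
[E]+\theta\,(D\cdot E)\,R=\kappa\,(\ell_1+\theta b\rho\,\ell_2).
\]
Hence $\theta=a_2/(a_1b\rho)$ satisfies (2).

The pullback of $\sigma$ to $H^\circ\times\P^1$ comes from $H^\circ$, because $\P^1$ has no holomorphic one-forms. The evaluation map is generically submersive onto $D$. So the curves of $H^\circ$ are tangent to the rank one foliation $\ker(\sigma|_D)$ on the smooth locus of $D$. In particular, at most one branch of one such curve passes through a given smooth point. For $D^\circ$ take a dense open set of smooth points which are of the form $r(0)$ with $r\in H^\circ$ and $r'(0)\neq 0$. Given $p\in D^\circ$, the map $r$ is unique up to the automorphisms of $\P^1$ fixing $0$.
\end{proof}

\section{Elliptic curves in the fibers}\label{sec fibers}

Let $U$ be a small ball in the base of $\pi_1$ over which the fibers $A_x$ are smooth. We use action-angle coordinates, see \cite{DM96}. They identify $\pi_1^{-1}(U)$ with a quotient of $U\times\C^n$ in such a way that
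\[
\sigma=\sum_i dx_i\wedge dy_i,\qquad A_x=\C^n/\Lambda_x,\qquad \Lambda_x\otimes\Q=\Q^n+\tau(x)\Q^n .
\]
Here $\tau$ is the Hessian matrix of a holomorphic function on $U$, and $\Img\tau>0$. The Hermitian form of $h|_{A_x}$ is a positive multiple of $y^t(\Img\tau)^{-1}\bar y'$. For $x\in U$ and $0\neq v\in\C^n$ we put
\[
\Psi(x,v)=(-\tau(x)v,\,v)\in\C^{2n},\qquad J=\frac{\partial(\tau(x)v)}{\partial x},\qquad e=\Img\tau(x)\,\bar v .
\]
The matrix $J$ is symmetric, and $\Psi$ is a local isomorphism exactly where $\det J\neq 0$. The Hermitian complement of $e$ is $e^\perp=\{y\mid v^ty=0\}$.

\begin{definition}
The pair $(x,v)$ is \emph{nondegenerate} if $\det J\neq0$ and $e^tJ^{-1}e\neq 0$. It is \emph{rational} if $\Psi(x,v)\in\Q(i)^{2n}$.
\end{definition}

The use of the Ax--Schanuel theorem in the next lemma follows \cite{ACZ20}. The way in which the lemma produces elliptic curves is the density argument of Colombo and Pirola \cite{CP90}.

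\begin{lemma}\label{lem nondegenerate}
For $x$ outside a proper analytic subset of $U$, the pair $(x,v)$ is nondegenerate for all $v$ in a dense open subset of $\C^n$. The rational pairs are dense among the nondegenerate ones.
\end{lemma}

\begin{proof}
We need the following case of the Ax--Schanuel theorem \cite[Theorem 1.1]{BT19}. Let $Z$ be a smooth variety with a family of polarized abelian varieties whose monodromy is Zariski dense in $\mathrm{Sp}_{2n}$. Let $V$ be a subvariety of the Lagrangian Grassmannian of $\C^{2n}$. If a connected local analytic submanifold $U'\subset Z$ is Zariski dense and a local period map sends it into $V$, then $\dim U'\leq\dim Z-\codim V$.

Suppose that $\det J$ vanishes identically. Choose $(x,v)$ such that $\Psi$ has locally constant rank, the period map is immersive at $x$, and $A_x$ has Mumford--Tate group $\mathrm{GSp}_{2n}$. The fiber of $\Psi$ through $(x,v)$ gives a connected submanifold $U'\ni x$ of $U$ of positive dimension. The period map $x'\mapsto\{(-\tau(x')v',v')\mid v'\in\C^n\}$ sends $U'$ into the variety $V$ of Lagrangian subspaces containing $\Psi(x,v)$, which has codimension $n$. Let $Z$ be the smooth locus of the Zariski closure of $U'$ in the set of regular values of $\pi_1$. The generic Mumford--Tate group on $Z$ is $\mathrm{GSp}_{2n}$. The connected algebraic monodromy group of $Z$ is normal in its derived group \cite{An92}, and it is nontrivial since the period map is not constant on $Z$. So it equals $\mathrm{Sp}_{2n}$. We obtain $\dim U'\leq\dim Z-n\leq 0$, a contradiction.

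Now fix $x$ such that $\det J$ is a nonzero polynomial in $v$. The adjugate of $J$ is symmetric and holomorphic in $v$, while $e$ is the image of $\bar v$ under a linear isomorphism. Therefore $\det J\cdot e^tJ^{-1}e$ is a nonzero polynomial in $v$ and $\bar v$. This proves the first claim. The second one holds because $\Psi$ is open at nondegenerate pairs.
\end{proof}

\begin{lemma}\label{lem handle}
Let $(x,v)$ be rational and nondegenerate. Then the image of $\C e$ in $A_x$ is an elliptic curve. Let $E$ be a translate of it, and let $\nu:E'\to E\subset X$ be a connected finite \'etale cover.
\begin{enumerate}
\item There is a smooth curve germ $x\in\Delta\subset U$ along which the elliptic subgroup deforms. Its period is a coordinate on $\Delta$.
\item The deformations of $(E',\nu)$ in $X$ are unobstructed. They are the corresponding covers of the translates of these subgroups, and they depend on $n$ parameters.
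\item If a tangent vector $\dot p$ of $X$ at a point of $E$ projects to a nonzero tangent vector of $\Delta$, then $\sigma(\dot p,e)\neq 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\zeta=\Psi(x,v)$. The projection $\C^{2n}\to\C^n$ given by $(\alpha,\beta)\mapsto\alpha+\tau(x)\beta$ sends $\zeta$ to $0$ and $\bar\zeta$ to $2ie$. So it sends the rational vectors $\Rea\zeta$ and $\Img\zeta$ to $ie$ and $-e$. This gives the elliptic curve.

For small $s\in\C$ define $(x(s),v(s))=\Psi^{-1}(\zeta+s\bar\zeta)$. The projection at $x(s)$ kills $\zeta+s\bar\zeta$. Hence the same rational plane defines an elliptic curve in $A_{x(s)}$, whose period is a M\"obius transform of $s$. Differentiating at $s=0$ gives $\dot v=\bar v$ and $J\dot x=-2ie$. Thus $\dot x\neq0$, which proves (1). Also $\dot x^te=-2i\,e^tJ^{-1}e\neq0$, which proves (3).

The normal bundle of $\nu$ is an extension
\[
0\to(\C^n/\C e)\otimes\sO_{E'}\to N_\nu\to T_xU\otimes\sO_{E'}\to0 .
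\]
Its connecting map is induced by the Kodaira--Spencer map of the fibration. Up to a nonzero constant, the Kodaira--Spencer class of $\dot x\in T_xU$ is the antilinear map $y\mapsto\dot\tau\,(\Img\tau)^{-1}\bar y$, and its value at $e$ is $J\dot x$. So the connecting map is $\dot x\mapsto J\dot x \bmod \C e$. Its kernel is $T_x\Delta$, and $h^0(N_\nu)=n$. The family described in (2) is smooth of dimension $n$, and its tangent space maps isomorphically onto $H^0(N_\nu)$. Hence it is the full deformation space.
\end{proof}

\subsection{The intersection with $D$}\label{subsec functions}
The divisor $\Theta_x=D\cap A_x$ is ample, with class proportional to $h|_{A_x}$. Let $p\in\Theta_x$ be a smooth point of $D$ at which $e$ is transversal to $D$. Near $p$ we can write
\[
\Theta_x=\{p+\xi+g(\xi)\,e\mid \xi\in e^\perp\}
\]
for a holomorphic function germ $g$ on $(e^\perp,0)$ with $g(0)=0$. For points $p_1,p_2,\ldots$ we denote these germs by $g_1,g_2,\ldots$

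Suppose that an elliptic curve $E\subset A_x$ with direction $e$ meets $D$ transversally, and let $p_1,\ldots,p_N$ be all the points of intersection. Then
\begin{equation}\label{eq abel}
g_1+\cdots+g_N=0 .
\end{equation}
Indeed, by the Appell--Humbert theorem a translation by $\xi\in e^\perp$ does not change the restriction of $\sO(\Theta_x)$ to $E$. So the divisors $\sum_i[p_i+g_i(\xi)e]$ on $E$ are linearly equivalent, and Abel's theorem applies.

\begin{proposition}\label{prop critical}
Let $O\subset X$ be a nonempty Euclidean open set. For a suitable ball $U$ there is an elliptic curve $E\subset A_x$ as in Lemma \ref{lem handle} with the following properties.
\begin{enumerate}
\item $E$ meets $O$.
\item $E$ meets $D$ transversally, in points $p_1,\ldots,p_N$ which all lie in $D^\circ$.
\item There are $\psi_1,\ldots,\psi_N\in\Q$ with $\sum\psi_i=0$ such that $\sum\psi_ig_i$ has a nondegenerate critical point at $0$.
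\end{enumerate}
\end{proposition}

\begin{proof}
Let $D^*\subset D^\circ$ be the dense open set where $\pi_1|_D$ is a submersion. Choose $U\subset\pi_1(O)$ such that $D^*\cap A_x$ is dense in $\Theta_x$ for all $x\in U$.

We start with a very general $x\in U$. Then $A_x$ is simple, so every component of $\Theta_x$ is ample and has a dominant Gauss map \cite[\S4.4]{BL04}. Hence for general $v$ there is a point $p_1\in D^*\cap A_x$ at which the tangent space of $\Theta_x$ is $e^\perp$ and the Gauss map is a local isomorphism. This means that $g_1$ has a nondegenerate critical point at $0$. By Lemma \ref{lem nondegenerate} we may assume that $(x,v)$ is nondegenerate. We may also assume that $\C e$ has dense image in $A_x$, since this excludes only countably many proper real subspaces for $v$.

The dense line $p_1+\C e$ meets $O$. It also meets a small neighbourhood of $p_1$ in $\Theta_x$ in a dense subset. As $dg_1$ is a local isomorphism at $0$, we find points $p_2,\ldots,p_n\in D^*$ on this line at which $e$ is transversal to $D$, and such that $dg_2(0),\ldots,dg_n(0)$ are linearly independent.

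Now move $(x,v)$ slightly. By the implicit function theorem $p_1$ can be continued so that $g_1$ keeps its nondegenerate critical point at $0$. The intersection with $O$ and the points $p_2,\ldots,p_n$ with their properties persist, since they are given by open conditions on a compact part of the line. By Lemma \ref{lem nondegenerate} we may thus give up the density of the line and assume instead that $(x,v)$ is rational. The line becomes an elliptic curve $E_0$.

The set $\Theta_x\setminus D^*$ has dimension at most $n-2$. Together with generic smoothness for the projection of $\Theta_x$ along $E_0$, this shows that $E_0+\xi$ satisfies (2) for all small $\xi\in e^\perp$ outside a proper analytic subset $\Xi$. For small $\chi=(\chi_2,\ldots,\chi_n)\in\C^{n-1}$ the function
\[
g_1+\chi_2g_2+\cdots+\chi_ng_n
\]
has a nondegenerate critical point $\xi(\chi)$ near $0$. By the choice of $p_2,\ldots,p_n$, the map $\chi\mapsto\xi(\chi)$ is a local isomorphism. A proper analytic subset of a ball around $0$ cannot contain all its rational points. So there are arbitrarily small $\chi\in\Q^{n-1}$ with $\xi(\chi)\notin\Xi$.

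The curve $E=E_0+\xi(\chi)$ satisfies (1) and (2). Number its intersection points with $D$ so that the first $n$ of them are the continuations of $p_1,\ldots,p_n$. Put $\chi_1=1$, and $\chi_i=0$ for $i>n$. By \eqref{eq abel} the numbers $\psi_i=\chi_i-\frac1N\sum_j\chi_j$ satisfy (3).
\end{proof}

\section{Deformations of combs}\label{sec combs}

We refer to \cite[I.2, II.1, II.7]{Ko96} for spaces of maps, their obstructions, and the technique of attaching rational curves.

\subsection{The comb}\label{subsec comb}
Take $E$ and $\psi_i$ as in Proposition \ref{prop critical}, and $\theta$ as in Lemma \ref{lem teeth}. After multiplying all $\psi_i$ by a small positive rational number we have $0<\theta+\psi_i<1$. Choose a positive integer $d$ such that all $d(\theta+\psi_i)$ are integers, and a connected \'etale cover $\nu:E'\to E$ of degree $d$. For each $i$ select $d(\theta+\psi_i)$ of the $d$ points above $p_i$. This gives $k=\theta dN$ distinct points $z_1,\ldots,z_k\in E'$.

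Let $C$ be the nodal curve obtained by attaching a copy $R_j$ of $\P^1$ to $E'$ for each $j$, gluing $0$ to $z_j$. Choose $r_j\in H^\circ$ with $r_j(0)=\nu(z_j)$. The maps $\nu$ and $r_j$ define $f:C\to X$. Its class
\[
\beta=d\,([E]+\theta NR)
\]
is a positive multiple of $h$ by Lemma \ref{lem teeth}.

Let $S_0$ be the deformation space of the pointed curve $(E',z_1,\ldots,z_k)$. It is smooth of dimension $k$. Let $z$ be a flat coordinate on these elliptic curves and let $w$ be the standard coordinate on $\P^1$. Smoothing the nodes by $(z-z_j)w=\eps_j$ gives a family $\sC\to S=S_0\times(\C^k,0)$ of curves of arithmetic genus one. They are of compact type, so the period $\varpi$ of their Jacobians is a holomorphic function on $S$.

Let $\sM\to S\times M$ be the germ at $f$ of the space of maps from the fibers of $\sC$ to the fibers of $\gX$. Let $\sM_0\subset\sM$ be the subspace defined by $\eps=0$ and $\mu=0$. Its points $m$ are combs $f_m:C_m\to X$. We keep the symbols $\nu$, $E$, $p_i$, $r_j$ for the data of such a comb, and we rescale $e$ so that $e=d\nu(\partial_z)$. The maps $r_j$ need not be immersions, and we do not assume that $\sM_0$ is reduced.

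\begin{lemma}\label{lem dimension}
The restriction map from $\sM_0$ to the deformation space of $(E',\nu)$ has fibers of dimension at most $2k$. In particular $\dim\sM_0\leq n+2k$.
\end{lemma}

\begin{proof}
Small deformations of $r_j$ in $X$ stay in $H^\circ$, so they map into $D$. Given $\nu$, the point $z_j$ is therefore determined by the condition $\nu(z_j)\in D$. Now apply Lemma \ref{lem teeth}(3) and Lemma \ref{lem handle}(2).
\end{proof}

\subsection{Residues of obstructions}
For a collection $P$ of principal parts of a vector bundle, we write $\partial P$ for its coboundary in $H^1$. On a smooth compact curve we normalize the trace $\tr:H^1(\Omega^1)\to\C$ so that $\tr\partial P$ is the sum of the residues of $P$. We identify $H^1(T_X)$ with $H^1(\Omega^1_X)$ by $\eta\mapsto\sigma(\,\cdot\,,\eta)$. We identify the latter with $H^{1,1}(X)$ so that the class of a divisor with local equations $s$ is $\partial(ds/s)$.

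Let $m\in\sM_0$. Regard $\xi\in\C^n$ as a translation invariant vector field on the fiber of $\pi_1$ which contains $E$. For $o\in H^1(C_m,f_m^*T_X)$ put
\[
\lambda_\xi(o)=\tr\big(\sigma(\xi,o|_{E'})\,dz\big),\qquad
\lambda_j(o)=\tr\big(\sigma(dr_j,o|_{R_j})\big).
\]
Together these forms define a linear map
\[
\lambda^m:H^1(C_m,f_m^*T_X)\to(\C^n)^\vee\oplus\C^k .
\]

\begin{lemma}\label{lem cosection}
The map $\lambda^m$ is surjective. It annihilates all obstructions of $\sM_0\to S_0$ at $m$.
\end{lemma}

\begin{proof}
Pullback to the normalization of $C_m$ is surjective on $H^1$. On $E'$ the sections $\sigma(\xi,\cdot)\,dz$ are nonzero for $\xi\neq0$, and on $R_j$ the section $\sigma(dr_j,\cdot)$ is nonzero. Surjectivity follows from Serre duality.

A deformation over $S_0$ keeps the nodes. So an obstruction restricts on each component to an obstruction for that component. On $E'$ it lies in the image of $H^1(T_{E'})$, by Lemma \ref{lem handle}(2). It is killed by $\lambda_\xi$ because $\sigma(\xi,e)=0$. On $R_j$ we use the semiregularity theorem for maps \cite{Ra95,Ia11}. For a map $r:\P^1\to X$ to a fixed compact K\"ahler manifold, it says that contraction with a holomorphic two-form, $H^1(r^*T_X)\to H^1(\Omega^1_{\P^1})$, annihilates all obstructions.
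\end{proof}

For $\gamma=(\eta,\eps)\in H^{1,1}(X)\oplus\C^k$ let $\ob_m(\gamma)\in H^1(C_m,f_m^*T_X)$ be the obstruction to extending $f_m$ to first order in the direction $\gamma$. Let $c_i$ be the linear form on $\C^n$ which vanishes on the vectors tangent to $D$ at $p_i$ and satisfies $c_i(e)=1$. Its restriction to $e^\perp$ is $-dg_i(0)$. We call $m$ \emph{critical} if $\sum\psi_ic_i=0$. By Proposition \ref{prop critical}(3), the point $f$ is critical.

\begin{proposition}\label{prop first order}
The kernel of $\lambda^m\circ\ob_m$ on $\NS(X)_\C\oplus\C^k$ is zero if $m$ is not critical. If $m$ is critical, it is spanned by one vector $(\eta,\eps)$. This vector satisfies $\eta\neq0$, $q(\eta,h)=0$, and $\eps_j\neq0$ for all $j$.
\end{proposition}

\begin{proof}
In a chart of $X$ centered at the image of the $j$-th node, $f_m$ is given by $\nu(z)+r_j(w)$. The same formula extends $f_m$ to the curve $(z-z_j)w=\eps_j$. To first order this extension differs from the constant one by $\eps_jr_j'(0)/(z-z_j)$ on the first branch, and by $\eps_je/w$ on the second. Up to the signs of $\eta$ and $\eps$, which do not affect the statement, we therefore have
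\[
\ob_m(\eta,\eps)=f_m^*\eta-\sum_j\eps_jo_j,\qquad
o_j|_{E'}=\partial\Big(\frac{r_j'(0)}{z-z_j}\Big),\qquad
o_j|_{R_j}=\partial\Big(\frac ew\Big),
\]
and $o_j$ restricts to zero on the other components.

Put $\delta_j=\eps_j\,\sigma(e,r_j'(0))$. By Lemma \ref{lem teeth}(3) we have $\sigma(e,r_j'(0))\neq0$, and $\eps_j\,\sigma(\xi,r_j'(0))=\delta_jc_i(\xi)$ if $z_j$ lies above $p_i$. Write $\eta=\alpha\ell_1+\alpha'D$. Since $D\cdot R=0$, we find
\begin{equation}\label{eq tooth}
\lambda_j(\ob_m(\eta,\eps))=\alpha\rho+\delta_j .
\end{equation}
A multiple of $\ell_1$ is represented by a divisor disjoint from $E$, so $\lambda_\xi(f_m^*\ell_1)=0$. If $s$ is a local equation of $D$, the form $(ds(\xi)/s)\,dz$ has residue $c_i(\xi)$ at each of the $d$ points above $p_i$. Suppose that \eqref{eq tooth} vanishes for all $j$. Since $d(\theta+\psi_i)$ of the $z_j$ lie above $p_i$, we obtain
\begin{align*}
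\lambda_\xi(\ob_m(\eta,\eps))
&=d\alpha'\sum_ic_i(\xi)+d\alpha\rho\sum_i(\theta+\psi_i)\,c_i(\xi)\\
&=d(\alpha'+\alpha\rho\theta)\sum_ic_i(\xi)+d\alpha\rho\sum_i\psi_ic_i(\xi).
\end{align*}
For $\xi=e$ this equals $dN(\alpha'+\alpha\rho\theta)=\eta\cdot\beta$. The kernel is thus given by
\[
\delta_j=-\alpha\rho,\qquad\alpha'=-\alpha\rho\theta,\qquad\alpha\sum_i\psi_ic_i=0 .
\]
The claims follow, as $\beta$ is a multiple of $h$.
\end{proof}

\subsection{Equations for $\sM$}
Put $l=h^0(C,f^*T_X)$. The curve $C$ has arithmetic genus one and $c_1(X)=0$, so $h^1(C,f^*T_X)=l$ as well. Embed $\sM$ over $S\times M$ into $V=(\C^l,0)\times S\times M$, with ideal $I$. Then $\sM_0$ is embedded into $V_0=(\C^l,0)\times S_0$, and its ideal $I_0$ is the image of $I$. We regard the vectors $\gamma=(\eta,\eps)$ as tangent vectors of $V$ along $V_0$.

\begin{lemma}\label{lem equations}
The ideal $I$ is generated by functions $F_1,\ldots,F_{l-n-k}$ and $G_1,\ldots,G_{n+k}$, where the $G_a$ vanish on $V_0$ and have the following properties.
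\begin{enumerate}
\item If $\lambda^f(\ob_f(\gamma))=0$, then $\partial_\gamma G_a(f)=0$ for all $a$.
\item If $m\in\sM_0$ and $\partial_\gamma G_a(m)=0$ for all $a$, then $\lambda^m(\ob_m(\gamma))=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gm_m$ be the maximal ideal of $\sO_{V,m}$. The obstruction to extending the universal map from $\sO_{V,m}/I$ to $\sO_{V,m}/\gm_mI$ is a linear map
\[
\omega_m:(I/\gm_mI)^\vee\to H^1(C_m,f_m^*T_X).
\]
It sends the functional $\partial_\gamma$ to $\pm\ob_m(\gamma)$. Its kernel consists of the derivatives in the directions of $\C^l$. As $l$ is the relative embedding dimension at $f$, the map $\omega_f$ is injective. In particular $I$ can be generated by $l$ elements.

By Lemma \ref{lem cosection}, $\omega_m$ sends the subspace $(I_0/\gm_mI_0)^\vee$ into $\ker\lambda^m$, and $\dim\ker\lambda^f=l-n-k$. So $I_0$ can be generated by $l-n-k$ elements. On the other hand, $\dim V_0=l+k$, so by Lemma \ref{lem dimension} the codimension of $\sM_0$ in $V_0$ is everywhere at least $l-n-k$. This has two consequences. First, $\omega_f$ maps $(I_0/\gm_fI_0)^\vee$ onto $\ker\lambda^f$. Second, if $F_1,\ldots,F_{l-n-k}\in I$ lift generators of $I_0$, their images form a basis of $I_0/\gm_mI_0$ for every $m\in\sM_0$.

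Complete the $F_b$ to a system of $l$ generators of $I$. After subtracting combinations of the $F_b$, the additional generators $G_a$ vanish on $V_0$. By the second consequence, $(I_0/\gm_mI_0)^\vee$ is exactly the annihilator of the $G_a$ in $(I/\gm_mI)^\vee$. This proves (2). Claim (1) follows from the first consequence and the injectivity of $\omega_f$.
\end{proof}

\begin{theorem}\label{thm smoothing}
Let $X$ be doubly fibered, let $h$ be ample, and let $O\subset\gX$ be an open set which meets $X$. Every neighbourhood of $0$ in $M_h$ contains a nonempty open set of points $\mu$ for which $X_\mu$ contains a non-isotrivial symplectic elliptic surface meeting $O$.
\end{theorem}

\begin{proof}
Construct the comb from a curve $E$ which meets $O$. Let $(\eta^0,\eps^0)$ span the kernel of Proposition \ref{prop first order} at $f$. Choose coordinates $(t,t',u)$ on $M$, with $u\in\C^{\dim M-2}$, such that $M_h=\{t'=0\}$ and such that at the origin $\partial_t=\eta^0$ and $\partial_t,\partial_{t'}$ span $\NS(X)_\C$. We pass to a chart of the blow-up of $V$ along $V_0$ by substituting
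\[
t'=t\,\hat t',\qquad u=t\,\hat u,\qquad\eps=t\,\hat\eps .
\]
The functions $\hat G_a=G_a/t$ are holomorphic there. On $t=0$ they are the derivatives $\partial_\gamma G_a$, where $\gamma$ has the coordinates $(1,\hat t',\hat u,\hat\eps)$. By Lemma \ref{lem equations}(1), the $F_b$ and the $\hat G_a$ vanish at the point $\hat f$ above $f$ given by $\hat t'=0$, $\hat u=0$, $\hat\eps=\eps^0$. Let $\sW$ be an irreducible component of the germ of their zero set at $\hat f$. It maps to $\sM$. Since there are $l$ equations,
\begin{equation}\label{eq lower bound}
\dim\sW\geq2k+\dim M .
\end{equation}

We claim that the fiber of $(t,\hat u,\varpi):\sW\to\C^{\dim M}$ through $\hat f$ has dimension at most $2k$. A point of this fiber consists of a comb $m\in\sM_0$ and a vector $\gamma\in\NS(X)_\C\oplus\C^k$ with first coordinate $1$. By Lemma \ref{lem equations}(2) and Proposition \ref{prop first order}, $m$ is critical and determines $\gamma$. As $\varpi$ is fixed, Lemma \ref{lem handle} shows that the elliptic curve of $m$ is a translate $E+\xi$ of the original one, with $\xi\in e^\perp$ small. The condition that $m$ is critical reads $\sum\psi_i\,dg_i(\xi)=0$. So $\xi=0$ by Proposition \ref{prop critical}(3), and the claim follows from Lemma \ref{lem dimension}.

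All nearby fibers then have dimension at most $2k$ too. Comparing with \eqref{eq lower bound}, we see that $t$ does not vanish identically on $\sW$, and that $(\hat u,\varpi)$ is generically a submersion on each component of the divisor $\{t=0\}$. Normalize $\sW$, and choose a general point of this divisor lying over a point close to $\hat f$. There both the space and the reduced divisor are smooth. So there are local coordinates $(t_1,\hat u,\varpi,\ldots)$ in which $t$ is a power of $t_1$.

Let $\Phi$ be the universal map, near a point of $E'$ which is not a node and maps into $O$. At the chosen point $\partial_\varpi$ is tangent to the divisor $t_1=0$, along which the maps are combs in $X$. By Lemma \ref{lem handle}(1) and (2), $\partial_\varpi\Phi$ projects to a nonzero tangent vector of $\Delta$. Lemma \ref{lem handle}(3), which is an open condition along $\Delta$, gives
\begin{equation}\label{eq nonzero}
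\sigma(\partial_\varpi\Phi,\partial_z\Phi)\neq0 .
\end{equation}

Now let $t_1\neq0$. All $\eps_j$ are nonzero, so the source curve is smooth of genus one. Its image in $X_\mu$ has class $\beta$, which forces $\mu\in M_h$. Hence $\mu=(t,0,t\hat u)$. This point depends only on $(t_1,\hat u)$, and it runs through an open subset of $M_h$ close to $0$. For each such $\mu$, varying $\varpi$ gives a holomorphic family of maps from elliptic curves to $X_\mu$ whose images meet $O$. By continuity it satisfies \eqref{eq nonzero} for the symplectic form of $X_\mu$.

Since $X_\mu$ is projective, this family is an arc in an algebraic parameter space of maps. At a general point of the arc its Zariski closure is smooth, and we may replace the arc by an algebraic curve with the same tangent. The images then sweep out an algebraic surface which meets $O$ and on which the symplectic form does not vanish. Such a surface is not uniruled, so the general image curve has geometric genus one. Its normalization is the target of an isogeny of bounded degree from the source curve. Hence its $j$-invariant is not constant.
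\end{proof}

\section{Density and existence}\label{sec main}

Now let $(X,h)$ be any polarized irreducible symplectic manifold with $b_2\geq7$. Embed $X$ by a high multiple of $h$. A suitable Zariski neighbourhood $T$ of $X$ in the Hilbert scheme is a smooth irreducible variety, carries a smooth family of polarized deformations of $X$, and maps submersively to $M_h$ near $X$.

\begin{theorem}\label{thm density}
Let $(X,h)$ be a polarized irreducible symplectic manifold with $b_2\geq 7$. On a very general deformation of $(X,h)$ the union of the non-isotrivial symplectic elliptic surfaces is Zariski dense. It is dense in the Euclidean topology for all deformations in a countable intersection of dense open subsets of $\Def(X,h)$.
\end{theorem}

\begin{proof}
Trivialize the family over $M_h$ differentiably, and let $O_1,O_2,\ldots$ be a basis of nonempty open subsets of $X$. Let $M_i\subset M_h$ be the interior of the set of those $\mu$ for which $X_\mu$ contains a non-isotrivial symplectic elliptic surface meeting $O_i$. By Theorem \ref{thm smoothing} the closure of $M_i$ contains every doubly fibered point. By Proposition \ref{prop special} the set $M_i$ is dense. Euclidean density holds on $\bigcap_iM_i$.

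The family over $T$ is defined over a countable algebraically closed field $K$. The very general points of $T$ lie over the generic point of $T_K$, so their fibers are conjugate under $\mathrm{Aut}(\C/K)$. By Baire's theorem one of these points maps into $\bigcap_iM_i$. Zariski density of the union of the non-isotrivial symplectic elliptic surfaces is an algebraic property, so conjugation preserves it.
\end{proof}

A curve of genus one may degenerate to a union of rational curves. The condition on the symplectic form prevents this from happening to a whole family.

\begin{theorem}\label{thm existence}
Every projective irreducible symplectic manifold with $b_2\geq 7$ contains a symplectic elliptic surface.
\end{theorem}

\begin{proof}
In the relative Hilbert scheme of the family over $T$, consider for $d\geq1$ the set $P_d$ of those subschemes $Z$ which are covered by stable maps to $Z$ of genus one and degree $d$. The points of the universal subscheme which are not covered form an open set, by the properness of the space of stable maps. The image of this set is open by flatness. So $P_d$ is closed. The sets $P_d$ have countably many irreducible components, and each of them is proper over $T$.

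Let $X'$ be a very general fiber and let $\Sigma\subset X'$ be a surface given by Theorem \ref{thm density}. It lies in a component $P$ of some $P_d$, and $P$ surjects onto $T$ because $X'$ is very general. The rational quadratic form $\alpha\mapsto\int_\Sigma\alpha^2$ on $h^\perp$ vanishes at the period of $X'$. This is a very general point of the quadric $q=0$. Hence
\begin{equation}\label{eq class}
\int_\Sigma\alpha^2=\kappa\,q(\alpha)\qquad\text{for all }\alpha\in h^\perp
\end{equation}
with a constant $\kappa$. Taking $\alpha=\sigma+\bar\sigma$ shows that $\kappa>0$.

Since $P$ is connected, \eqref{eq class} also holds for the cycle of a subscheme $Z\subset X$ parametrized by $P$. So $Z$ has a two-dimensional component $\Sigma_0$ with $\int_{\Sigma_0}\sigma\bar\sigma>0$. A general point of $\Sigma_0$ lies on an irreducible curve in $Z$ of geometric genus at most one and degree at most $d$. This curve lies in $\Sigma_0$, because the point is on no other component of $Z$. Thus $\Sigma_0$ is covered by an algebraic family of such curves. As $\sigma$ does not vanish on $\Sigma_0$, this surface is not uniruled, and the general curve has genus one.
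\end{proof}

\section{Application to the transcendental cohomology}\label{sec applications}

\begin{corollary}\label{cor transcendental}
Let $X$ be a projective irreducible symplectic manifold with $b_2\geq 7$. There are a smooth projective surface $Y$ with a fibration in curves of genus one and a morphism $Y\to X$ such that the transcendental part of $H^2(X,\Q)$ injects into $H^2(Y,\Q)$.
\end{corollary}

\begin{proof}
Let $Y$ be a resolution of the total space of a complete one-parameter family of curves of geometric genus one which covers the surface of Theorem \ref{thm existence}. The pullback of $\sigma$ to $Y$ is nonzero. The transcendental part of $H^2(X,\Q)$ is a simple Hodge structure, so pullback is injective on it.
\end{proof}

\subsection{Open questions}
The proof of Theorem \ref{thm existence} does not control where the surfaces go under specialization. We therefore do not know whether they are Zariski dense on every projective $X$. Our construction also gives no family of elliptic curves which covers $X$, and we leave open whether a very general polarized manifold of dimension at least four has one.

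\end{document}
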